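\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[The optimal constant in Kato's theorem]
{The optimal constant in Kato's theorem on positive eigenvalues of
Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a bounded real potential on $\R^d$ with
$|V(x)|\le (a+o(1))/|x|$ at infinity. Kato proved in 1959 that
$-\Delta+V$ has no eigenvalues above $a^2$. We show that it has no
eigenvalues above $4a^2/\pi^2$, in every dimension and without any
symmetry assumption, and that this threshold is optimal. We also
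find the optimal threshold in the Kato--Agmon--Simon theorem and,
above it, the optimal power in the lower bound for solutions at
infinity.
\end{abstract}
\maketitle

\section*{Introduction}

Let $d\ge2$ and let $V$ be a bounded measurable real-valued function
on $\R^d$. We study the positive eigenvalues of the Schr\"odinger
operator
\[
H=-\Delta+V
\]
in $L^2(\R^d)$, with domain $H^2(\R^d)$. We write $r=|x|$ and
$\partial_r=r^{-1}x\cdot\nabla$. The norm and the inner product of
$L^2$ are denoted by $\|\cdot\|$ and $(\cdot,\cdot)$.

Fix $a,b\ge0$. Our standing hypothesis is that $V=V_1+V_2$, where
$V_1$ and $V_2$ are real and bounded and, as $r\to\infty$,
\begin{equation}\label{e:hyp}
r|V_1(x)|\le a+o(1),\qquad V_2(x)=o(1),\qquad
x\cdot\nabla V_2\le b+o(1).
\end{equation}
The last condition means that, for each $\varepsilon>0$, the
inequality $x\cdot\nabla V_2\le b+\varepsilon$ holds in the sense of
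distributions outside some ball. No regularity of $V_1$ is required.
Put
\[
\Lambda(a,b)=\left(\frac a\pi+\sqrt{\frac{a^2}{\pi^2}+\frac b2}\,
\right)^2 .
\]

\begin{theorem}\label{t:main}
If \eqref{e:hyp} holds, then $H$ has no eigenvalues in
$(\Lambda(a,b),\infty)$. Conversely, every number in
$(0,\Lambda(a,b)]$ is an eigenvalue of $H$ for some potential
satisfying \eqref{e:hyp}.

In particular, if $|V(x)|\le(a+o(1))/|x|$, then every eigenvalue $E$
of $H$ satisfies
\[
E\le\frac{4a^2}{\pi^2},
\]
and the constant $4/\pi^2$ cannot be lowered in any dimension.
\end{theorem}

That a potential of size $1/r$ can produce a positive eigenvalue goes
back to von Neumann and Wigner \cite{NW}. Kato \cite{Kato} proved the
bound $E\le a^2$ for $V_2=0$. Agmon \cite{Agmon} and Simon
\cite{Simon69} allowed a long-range part $V_2$. Under hypotheses of
the form \eqref{e:hyp}, the known general bound is
\begin{equation}\label{e:old}
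E\le\tfrac14\bigl(a+\sqrt{a^2+2b}\,\bigr)^2 .
\end{equation}
A recent version, which admits magnetic fields and local
singularities, is due to Avramska-Lukarska, Hundertmark and
Kova\v r\'\i k \cite{AHK}. Another line of work, by Ionescu and
Jerison \cite{IJ} and by Koch and Tataru \cite{KT}, replaces pointwise
decay by integrability conditions and does not determine this
constant. The history is described in \cite{EK} and
\cite[Section 12]{Simon19}.

For ordinary differential operators, Kato's constant has long been
known not to be optimal. Halvorsen, and Atkinson and Everitt
\cite{AE}, found that on the half-line the right bound for $V_2=0$ is
$4a^2/\pi^2$; see also \cite{EK,Remling}. The factor $2/\pi$ is the
mean of $|\sin 2\varphi|$, where $\varphi$ is the Pr\"ufer angle of
the solution, which rotates at an asymptotically constant speed. This
result covers radial potentials on $\R^d$ as well. For general real
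potentials in dimension $d\ge2$ it leaves the optimal threshold
somewhere between $4a^2/\pi^2$ and $a^2$. To our knowledge, neither
end of this range had been improved. Theorem~\ref{t:main} closes the
gap, and it replaces $a$ by $2a/\pi$ in \eqref{e:old}.

We deduce Theorem~\ref{t:main} from a statement about solutions in
exterior domains. For $E>0$ let
\[
\theta=\frac{2a}{\pi\sqrt E}+\frac{b}{2E}.
\]
Thus $\theta<1$ if and only if $E>\Lambda(a,b)$.

\begin{theorem}\label{t:growth}
Let $E>0$.

(1) Suppose that \eqref{e:hyp} holds and that
$0\le s<(1-\theta)/2$. Let $\Omega=\{r>R_0\}$ with $R_0>0$. If
$u\in H^2_{\rm loc}(\Omega)$ solves $-\Delta u+Vu=Eu$ and
$r^{-s}u\in L^2(\Omega)$, then $u=0$.

(2) For all $a,b\ge0$ there are a radial potential satisfying
\eqref{e:hyp} and a nonzero solution $u\in H^2_{\rm loc}(\R^d)$ of
$-\Delta u+Vu=Eu$ such that
$(1+r)^{-(1-\theta)/2}u\in L^2(\R^d)$.
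\end{theorem}

The one-dimensional argument does not extend directly. Along a ray, a
solution in several dimensions contains all frequencies between
$-\sqrt E$ and $\sqrt E$. Its Pr\"ufer angle therefore need not
rotate uniformly, or even monotonically. The main new ingredient of
this paper says that the lower frequencies cannot increase the
quantity that matters.

\begin{theorem}\label{t:band}
Let $k>0$, and let $u\in L^2(\R)$ be a real-valued function whose
Fourier transform is supported in $[-k,k]$. Then
\[
\int_\R|u\,u'|\,dx\le\frac{2k}{\pi}\int_\R u^2\,dx .
\]
\end{theorem}

The Cauchy--Schwarz inequality gives the same estimate with $k$ in
place of $2k/\pi$, and this corresponds to Kato's constant.

Two standard techniques lead from Theorem~\ref{t:band} to
Theorem~\ref{t:growth}. One is IMS localization by a quadratic
partition of unity (see \cite[Section 3.1]{CFKS}), which reduces an
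estimate near infinity to a model with constant coefficients. The
other is the virial identity for exponentially weighted functions, in
the form used by Froese and Herbst \cite{FH}. The examples in
Theorem~\ref{t:growth}(2) are adaptations of the one-dimensional ones
in \cite{NW,AE}. Apart from textbook facts, such as unique
continuation for bounded potentials, the proofs are self-contained.

Theorem~\ref{t:band} is proved in Section~\ref{s:band}.
Section~\ref{s:model} treats the model operator and the localization.
In Section~\ref{s:weights} we derive a weighted estimate for $H-E$,
and Section~\ref{s:proofs} completes the proofs of
Theorems~\ref{t:main} and~\ref{t:growth}.

\section{An inequality for real band-limited functions}
\label{s:band}

By scaling, it is enough to prove Theorem~\ref{t:band} for $k=1$. We
use the unitary Fourier transform. Let $u\ne0$ be real and square
integrable, with $\supp\hat u\subset[-1,1]$. Then $u$ is real
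analytic, and $u$ and all its derivatives belong to $L^2(\R)$ and tend
to zero at infinity. Put
\[
v=u+u'',\qquad
m=\int(u^2-u'^2)\,dx=\int(1-\xi^2)|\hat u(\xi)|^2\,d\xi\ge0 .
\]
Since $\hat v=(1-\xi^2)\hat u$, we have
\begin{equation}\label{e:v}
\|v\|^2\le m .
\end{equation}

The analytic function $z=u-iu'$ has a discrete set of zeros. Outside
this set write $z=\rho e^{i\varphi}$ with $\rho>0$, so that
\[
u=\rho\cos\varphi,\qquad u'=-\rho\sin\varphi .
\]
The angle $\varphi$ is defined modulo $2\pi$ and is locally smooth.
The equation $z'=iz-iv$ gives
\begin{equation}\label{e:prufer}
\rho'=-v\sin\varphi,\qquad \rho\varphi'=\rho-v\cos\varphi .
\end{equation}
For an integer $j$, we extend $\rho e^{ij\varphi}$ and
$\rho^2e^{ij\varphi}$ by $0$ to the zeros of $z$. The extensions are
continuous, and by \eqref{e:prufer} their derivatives off the zeros
are bounded. Hence they are Lipschitz, and the zeros of $z$ contribute
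nothing when we integrate by parts.

\begin{lemma}\label{l:moments}
For every integer $n\ge3$,
\[
\left|\int\rho^2\cos n\varphi\,dx\right|\le m .
\]
\end{lemma}

\begin{proof}
For $j\ge2$ let $I_j=\int v\rho\cos j\varphi\,dx$. We first show that
\begin{equation}\label{e:Ij}
|I_j|\le m .
\end{equation}
Let $w_j=\rho e^{ij\varphi}$. By \eqref{e:prufer},
\[
w_j'-ijw_j=-v\,e^{ij\varphi}(\sin\varphi+ij\cos\varphi).
\]
Thus $w_j\in H^1(\R)$ and $|w_j'-ijw_j|\le j|v|$.

Since $\hat v$ is supported in $[-1,1]$, the formula
$\hat y_j(\xi)=i\hat v(\xi)/(\xi+j)$ defines a function
$y_j\in H^1(\R)$, and $-y_j'-ijy_j=v$. Therefore
\begin{equation}\label{e:parts}
|I_j|\le\left|\int vw_j\,dx\right|
=\left|\int y_j\,(w_j'-ijw_j)\,dx\right|\le j\|y_j\|\,\|v\| .
\end{equation}
The function $|\hat u|$ is even, because $u$ is real. Averaging over
$\xi$ and $-\xi$, we obtain
\[
j^2\|y_j\|^2=\int_{-1}^1
\frac{j^2(1-\xi^2)(j^2+\xi^2)}{(j^2-\xi^2)^2}\,
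(1-\xi^2)|\hat u(\xi)|^2\,d\xi .
\]
The fraction is at most $1$, since for $j\ge2$
\[
(j^2-\xi^2)^2-j^2(1-\xi^2)(j^2+\xi^2)
=\xi^2\bigl(j^4-3j^2+(j^2+1)\xi^2\bigr)\ge0 .
\]
So $j^2\|y_j\|^2\le m$. Together with \eqref{e:v} and
\eqref{e:parts}, this proves \eqref{e:Ij}.

Next, \eqref{e:prufer} gives
\[
(\rho^2\sin n\varphi)'=n\rho^2\cos n\varphi
-v\rho\,(2\sin\varphi\sin n\varphi+n\cos\varphi\cos n\varphi).
\]
Both terms on the right are integrable, and $\rho$ tends to zero at
infinity. Integrating and converting products into sums, we find
\[
\int\rho^2\cos n\varphi\,dx=
\Bigl(\frac12+\frac1n\Bigr)I_{n-1}+
\Bigl(\frac12-\frac1n\Bigr)I_{n+1}.
\]
This is a convex combination of $I_{n-1}$ and $I_{n+1}$, so the lemma
follows from \eqref{e:Ij}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:band}]
We have $|uu'|=\frac12\rho^2|\sin2\varphi|$, and
\[
\frac12|\sin2\varphi|=\frac1\pi-\frac2\pi\sum_{l=1}^\infty
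\frac{\cos4l\varphi}{4l^2-1},\qquad
\sum_{l=1}^\infty\frac1{4l^2-1}=\frac12 .
\]
The Fourier series converges uniformly and $\rho^2=u^2+u'^2$ is
integrable, so we may integrate term by term. By
Lemma~\ref{l:moments},
\[
\int|uu'|\,dx\le\frac1\pi\int(u^2+u'^2)\,dx+\frac m\pi
=\frac2\pi\int u^2\,dx . \qedhere
\]
\end{proof}

\begin{remark}
The constant in Theorem~\ref{t:band} is optimal. To see this, take
$u(x)=\phi(\eta x)\cos((k-\eta)x)$, where $\phi\neq0$ is a real
Schwartz function with $\supp\hat\phi\subset[-1,1]$, and let
$\eta\to0$.
\end{remark}

\section{The model operator}\label{s:model}

On a ball of fixed size far from the origin, the radial direction is
almost constant, and so is any slowly varying wave number. Our model
operator is therefore $\Delta+\kappa^2$ with a constant $\kappa>0$,
and $\partial_r$ is replaced by the derivative $\partial_e$ along a
fixed unit vector $e$.

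\begin{lemma}\label{l:model}
For each $\eta\in(0,1)$ there is a constant $C_\eta$ such that
\[
\int|\psi\,\partial_e\psi|\,dx\le
\Bigl(\frac2\pi+\eta\Bigr)\kappa\|\psi\|^2
+C_\eta\kappa^{-3}\|(\Delta+\kappa^2)\psi\|^2
\]
for all $\kappa>0$, all unit vectors $e$ and all real
$\psi\in H^2(\R^d)$.
\end{lemma}

\begin{proof}
After a dilation and a rotation, $\kappa=1$ and
$\partial_e=\partial/\partial x_1$. Write $\psi=\psi_0+\psi_1$, where
$\hat\psi_0$ is the restriction of $\hat\psi$ to the ball
$|\xi|\le1+\eta/2$. Both functions are real. For almost every
$x'\in\R^{d-1}$, the function $\psi_0(\cdot,x')$ satisfies the
hypotheses of Theorem~\ref{t:band} with $k=1+\eta/2$. Integration in
$x'$ gives
\[
\int|\psi_0\,\partial_e\psi_0|\,dx\le
\Bigl(\frac2\pi+\frac\eta2\Bigr)\|\psi\|^2 .
\]
By Plancherel's theorem, $\|\psi_0\|_{H^1}\le2\|\psi\|$ and
$\|\psi_1\|_{H^1}\le c_\eta\|(\Delta+1)\psi\|$. Hence the three
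products involving $\psi_1$ contribute at most
\[
2\|\psi_0\|_{H^1}\|\psi_1\|_{H^1}+\|\psi_1\|_{H^1}^2
\le\frac\eta2\|\psi\|^2+C_\eta\|(\Delta+1)\psi\|^2 . \qedhere
\]
\end{proof}

We now let the direction and the wave number vary. Given a positive
function $k$ and a function $\psi$, we use the notation
\[
\cN=\|\nabla\psi\|^2+\|k\psi\|^2 .
\]

\begin{proposition}\label{p:local}
For all $k_0>0$ and $\varepsilon>0$ there are $C_0,R_1,\delta_1>0$
with the following property. Let $k:\R^d\to[k_0,\infty)$ have
Lipschitz constant at most $\delta_1$, and let $\psi\in H^2(\R^d)$ be
real, with compact support in $\{r>R_1\}$. Then
\begin{equation}\label{e:local}
\int|\psi\,\partial_r\psi|\,dx\le\frac2\pi\int k\psi^2\,dx
+\varepsilon\cN+C_0\|k^{-1}(\Delta+k^2)\psi\|^2 .
\end{equation}
\end{proposition}

No upper bound on $k$ is assumed. This will allow us to use
arbitrarily strong exponential weights.

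\begin{proof}
Fix a real $\chi\in C_c^\infty(\R^d)$ with
$\sum_{\nu\in\Z^d}\chi(x-\nu)^2=1$. In this proof, $c$ denotes
constants that depend only on $d$, $\chi$ and $k_0$. For $L\ge1$ put
\[
\chi_\nu(x)=\chi(x/L-\nu),\qquad \psi_\nu=\chi_\nu\psi,\qquad
R_1=L^2,\qquad \delta_1=L^{-2}.
\]
The supports of the $\chi_\nu$ have diameter at most $cL$, and each
point lies in at most $c$ of them.

The sums below run over those $\nu$ for which $\psi_\nu\ne0$. For each
of them choose $x_\nu\in\supp\psi_\nu$, and set
$e_\nu=x_\nu/|x_\nu|$ and $k_\nu=k(x_\nu)$. On $\supp\chi_\nu$ we
have
\begin{equation}\label{e:freeze}
|x/r-e_\nu|\le c/L,\qquad |k(x)-k_\nu|\le c/L .
\end{equation}
We take $L$ so large that $1/2\le k(x)/k_\nu\le2$ there.

Differentiating $\psi^2=\sum\psi_\nu^2$ gives
$\psi\,\partial_r\psi=\sum\psi_\nu\,\partial_r\psi_\nu$. Moreover,
$\sum\|\psi_\nu\|_{H^1}^2\le c\cN$, because $k\ge k_0$. Hence
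\eqref{e:freeze} implies
\[
\int|\psi\,\partial_r\psi|\,dx\le
\sum_\nu\int|\psi_\nu\,\partial_{e_\nu}\psi_\nu|\,dx+cL^{-1}\cN .
\]
Apply Lemma~\ref{l:model} to $\psi_\nu$, with $\kappa=k_\nu$ and
$e=e_\nu$. By \eqref{e:freeze}, the main terms satisfy
\[
\sum_\nu\Bigl(\frac2\pi+\eta\Bigr)k_\nu\|\psi_\nu\|^2
\le\frac2\pi\int k\psi^2\,dx+c(\eta+L^{-1})\cN .
\]
For the remaining terms we write
\[
(\Delta+k_\nu^2)\psi_\nu=\chi_\nu(\Delta+k^2)\psi
+(k_\nu^2-k^2)\psi_\nu+2\nabla\chi_\nu\cdot\nabla\psi
+(\Delta\chi_\nu)\psi .
\]
The last three summands are supported in $\supp\chi_\nu$ and are
bounded by $cL^{-1}(k|\psi|+|\nabla\psi|)$. On that set we also have
$k_\nu^{-3}\le c\min(1,k^{-2})$. It follows that
\[
\sum_\nu k_\nu^{-3}\|(\Delta+k_\nu^2)\psi_\nu\|^2
\le c\|k^{-1}(\Delta+k^2)\psi\|^2+cL^{-2}\cN .
\]
This proves \eqref{e:local} with $C_0=cC_\eta$ and with
$c(\eta+L^{-1}+C_\eta L^{-2})$ in place of $\varepsilon$. It remains
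to choose first $\eta$ small and then $L$ large.
\end{proof}

\section{Dilations and a weighted estimate}\label{s:weights}

Let $A=x\cdot\nabla+d/2$ be the generator of dilations. For a real,
compactly supported $\psi\in H^2(\R^d)$, integration by parts gives
\begin{equation}\label{e:virial}
(-\Delta\psi,A\psi)=\|\nabla\psi\|^2,\qquad
(W\psi,A\psi)=-\frac12\int(x\cdot\nabla W)\psi^2\,dx,
\end{equation}
where $W$ is real and of class $C^1$ near $\supp\psi$. If $\psi$ is
smooth, the second formula holds for any bounded real $W$, with
$x\cdot\nabla W$ understood as a distribution. Consequently, if
$x\cdot\nabla V_2\le b+\varepsilon$ in $\{r>R\}$ and $\psi$ is
supported in this set, then
\begin{equation}\label{e:V2}
(V_2\psi,A\psi)\ge-\tfrac12(b+\varepsilon)\|\psi\|^2 .
\end{equation}
By mollification, \eqref{e:V2} remains true for $\psi\in H^2$ with
compact support in $\{r>R\}$.

We call a real function $G\in C^3[0,\infty)$
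\emph{$\delta$-admissible} if
\[
G'(r)\ge0,\qquad
|G''(r)|+|rG'''(r)|+|rG'(r)G''(r)|\le\delta,\qquad r\ge0 .
\]
Such a function may have arbitrarily large slope, and it need not be
convex.

\begin{proposition}\label{p:carleman}
Suppose that \eqref{e:hyp} holds, $E>0$ and $0\le s<(1-\theta)/2$.
There are $C,R,\delta>0$ such that
\begin{equation}\label{e:carleman}
\|r^{-s}e^{G(r)}w\|\le C\|r^{1-s}e^{G(r)}(H-E)w\|
\end{equation}
for every $\delta$-admissible $G$ and every real $w\in H^2(\R^d)$ with
compact support in $\{r>R\}$.
\end{proposition}

\begin{proof}
Let $\sigma=1-2s-\theta>0$. Apply Proposition~\ref{p:local} with
$k_0=\sqrt E$ and $\varepsilon=\sigma/(4a+4)$, and fix the resulting
constants $C_0,R_1,\delta_1$. Let $R\ge\max(1,R_1)$ and
$\delta\le\delta_1$. In this proof, $o(1)$ stands for a quantity that
tends to zero as $R\to\infty$ and $\delta\to0$, uniformly in $G$ and
$w$. The constants $C$ do not depend on $G$, $w$, $R$ or $\delta$.

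\smallskip
\emph{The conjugated equation.} Put
\[
F=G-s\log r,\qquad \psi=e^Fw,\qquad f=e^F(H-E)w,
\]
and
\[
k=\sqrt{E+G'^2},\qquad g=G'/r .
\]
Then $k\ge\sqrt E$, and the Lipschitz constant of $k$ is at most
$\delta$. For $r>R$ we have
\begin{equation}\label{e:g}
0\le g\le\frac kr\le\frac{k^2}{R\sqrt E}.
\end{equation}
Conjugation by $e^F$ gives
\begin{equation}\label{e:conj1}
f=-\Delta\psi+(2\nabla F\cdot\nabla+\Delta F)\psi+(V-E-F'^2)\psi .
\end{equation}
Since $2G'\partial_r=2gA-dg$, this can be written as
\begin{equation}\label{e:conj2}
f=-(\Delta+k^2)\psi+2gA\psi-\frac{2s}{r}\partial_r\psi+(V+W)\psi,
\end{equation}
where
\[
W=G''+(2s-1)g+\frac{s(2-d-s)}{r^2}.
\]
Note that $rg'=G''-g$. Admissibility and \eqref{e:g} therefore imply
\begin{equation}\label{e:W}
|W|+|rW'|\le o(1)\,k^2,\qquad r>R .
\end{equation}

\smallskip
\emph{The energy identity.} Pair \eqref{e:conj1} with $\psi$. The
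operator $2\nabla F\cdot\nabla+\Delta F$ is antisymmetric, so
\[
(f,\psi)=\|\nabla\psi\|^2-\|k\psi\|^2
+\int\Bigl(V+2sg-\frac{s^2}{r^2}\Bigr)\psi^2\,dx .
\]
As $V$ tends to zero at infinity, \eqref{e:g} gives
\begin{equation}\label{e:energy}
\bigl|\,\|\nabla\psi\|^2-\|k\psi\|^2\bigr|
\le|(f,\psi)|+o(1)\cN .
\end{equation}

\smallskip
\emph{The virial identity.} Pair \eqref{e:conj2} with $A\psi$ and use
\eqref{e:virial}. The result is
\begin{align*}
(f,A\psi)={}&\|\nabla\psi\|^2-2s\|\partial_r\psi\|^2
+2\int g\,(A\psi)^2\,dx\\
&+(V_2\psi,A\psi)+\int\Bigl(rV_1-\frac{sd}{r}\Bigr)
\psi\,\partial_r\psi\,dx\\
&+\int\Bigl(rG'G''-\frac12rW'+\frac d2V_1\Bigr)\psi^2\,dx .
\end{align*}
By admissibility, \eqref{e:W} and \eqref{e:hyp}, the last integral is
$o(1)\cN$. Using $s\ge0$, \eqref{e:V2} and \eqref{e:hyp} again, we
obtain
\begin{equation}\label{e:lower}
\begin{split}
(f,A\psi)\ge{}&(1-2s)\|\nabla\psi\|^2+2\int g\,(A\psi)^2\,dx\\
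&-\frac b2\|\psi\|^2-a\int|\psi\,\partial_r\psi|\,dx-o(1)\cN .
\end{split}
\end{equation}

\smallskip
\emph{Comparison with the model.} Solve \eqref{e:conj2} for
$(\Delta+k^2)\psi$ and divide by $k$. By \eqref{e:g}, we have
$g^2k^{-2}\le g/(R\sqrt E)$. Together with \eqref{e:W}, this shows
that
\[
\|k^{-1}(\Delta+k^2)\psi\|^2\le
o(1)\int g\,(A\psi)^2\,dx+o(1)\cN+C\|f\|^2 .
\]
Insert this bound into \eqref{e:local}, and the result into
\eqref{e:lower}. Since $C_0$ is fixed, the total coefficient of
$\int g\,(A\psi)^2\,dx$ is $2-o(1)$. It is positive for large $R$ and
small $\delta$, so this term may be dropped. Furthermore,
$a\varepsilon\le\sigma/4$, and $k\ge\sqrt E$ implies
\[
\frac b2\|\psi\|^2+\frac{2a}\pi\int k\psi^2\,dx\le\theta\|k\psi\|^2 .
\]
We arrive at
\[
(f,A\psi)\ge(1-2s)\|\nabla\psi\|^2-\theta\|k\psi\|^2
-\Bigl(\frac\sigma4+o(1)\Bigr)\cN-C\|f\|^2 .
\]
The first two terms on the right add up to
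\[
\frac\sigma2\,\cN+\frac{1-2s+\theta}{2}
\bigl(\|\nabla\psi\|^2-\|k\psi\|^2\bigr),
\]
and $0<1-2s+\theta<2$. Hence \eqref{e:energy} gives
\[
\Bigl(\frac\sigma4-o(1)\Bigr)\cN\le
|(f,A\psi)|+|(f,\psi)|+C\|f\|^2
\le C\|rf\|\,\cN^{1/2}+C\|rf\|^2 .
\]
Fix $R$ and $\delta$ so that the coefficient on the left is at least
$\sigma/8$. Then $E\|\psi\|^2\le\cN\le C\|rf\|^2$, which is
\eqref{e:carleman}.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:growth}(1)]
Since $V$ is real, we may assume that $u$ is real. The equation gives
$|\Delta u|\le C|u|$. The interior gradient estimate on unit balls
then shows that $r^{-s}\nabla u\in L^2(\{r>R_0+1\})$. Take $C$, $R$
and $\delta$ from Proposition~\ref{p:carleman}. We may increase $R$ so
that $R\ge R_0$.

Fix a smooth function $\zeta:\R\to[0,1]$ that equals $1$ on
$(-\infty,1]$ and $0$ on $[2,\infty)$. Put
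$\chi(x)=1-\zeta(r-R)$ and $\zeta_T(x)=\zeta(r/T)$, where $T>R+2$.
The function $w=\chi\zeta_Tu$ satisfies
\[
(H-E)w=-[\Delta,\chi]u-[\Delta,\zeta_T]u .
\]
The first commutator is supported in $\{R+1\le r\le R+2\}$. The second
is supported in $\{T\le r\le2T\}$, where
$r\,|[\Delta,\zeta_T]u|\le C(|u|+|\nabla u|)$.

Let $G$ be $\delta$-admissible and bounded. Then the contribution of
the second commutator to \eqref{e:carleman} tends to zero as
$T\to\infty$, and we obtain
\begin{equation}\label{e:cut}
\|r^{-s}e^G\chi u\|\le C\|r^{1-s}e^G[\Delta,\chi]u\| ,
\end{equation}
with $C$ independent of $G$.

We next construct bounded admissible weights of any given initial
slope $\alpha>0$. Let $\mu(\tau)=\zeta(N^{-1}\log\tau)$ for $\tau>0$,
and $\mu(0)=1$. This function is smooth, equals $1$ on $[0,1]$ and
vanishes for large $\tau$. Choose $N$ so large that
$\alpha^2|\tau\mu'(\tau)|\le\delta/2$ for all $\tau$. For $t>0$
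define
\[
G_t(r)=\alpha\int_0^r\mu(r'/t)\,dr' .
\]
The function $G_t$ is bounded and nondecreasing, and $G_t(r)=\alpha r$
for $r\le t$. With $\tau=r/t$ we have
\begin{gather*}
|rG_t'G_t''|=\alpha^2\mu(\tau)\,|\tau\mu'(\tau)|\le\delta/2,\\
|G_t''|+|rG_t'''|=\alpha t^{-1}
\bigl(|\mu'(\tau)|+|\tau\mu''(\tau)|\bigr).
\end{gather*}
So $G_t$ is $\delta$-admissible for all sufficiently large $t$. For
such $t$, \eqref{e:cut} yields
\[
e^{\alpha(R+3)}\|r^{-s}u\|_{L^2(\{R+3<r<t\})}
\le Ce^{\alpha(R+2)}\|r^{1-s}[\Delta,\chi]u\| .
\]
Here $C$ and $R$ do not depend on $t$ or $\alpha$. Letting first
$t\to\infty$ and then $\alpha\to\infty$, we find that $u=0$ for
$r>R+3$.

Finally, we use the unique continuation theorem
\cite[Theorem XIII.63]{RS}: if a function in $H^2_{\rm loc}$ of a
connected open set satisfies $|\Delta u|\le C|u|$ and vanishes on a
nonempty open subset, then it vanishes identically. Since $\Omega$ is
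connected, $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:growth}(2)]
Replacing $V(x)$ by $\lambda^2V(\lambda x)$ changes $(a,b,E)$ into
$(\lambda a,\lambda^2b,\lambda^2E)$ and preserves $\theta$. So we may
take $E=1$, and then $\theta=2a/\pi+b/2$.

Define $\pi$-periodic functions $q_1,q_2$ by
\[
q_1(r)=-a\sgn(\sin2r),\qquad q_2(r)=b\,(r-\pi/2),\qquad 0<r<\pi,
\]
and let $q=q_1+q_2$. Since $q$ is odd about $\pi/2$, we have
$\int_0^\pi q(t)\sin^2t\,dt=0$. Therefore
\[
p(r)=-\frac1{\sin^2r}\int_0^rq(t)\sin^2t\,dt
\]
is $\pi$-periodic and satisfies $|p(r)|\le C|\sin r|$. It solves
\[
p'+2p\cot r=-q ,
\]
so it is Lipschitz. Integration by parts gives its mean value:
\begin{equation}\label{e:mean}
\frac1\pi\int_0^\pi p\,dr=-\frac1\pi\int_0^\pi q(r)\sin r\cos r\,dr
=\frac a\pi+\frac b4=\frac\theta2 .
\end{equation}

For $r>2\pi$ set
\[
\Phi(r)=\int_{2\pi}^r\Bigl(\frac{p(t)}t+\frac{2\sin^2t}{t\log t}
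\Bigr)dt,\qquad
U(r)=r^{-(d-1)/2}e^{-\Phi(r)}\sin r .
\]
By \eqref{e:mean},
$\Phi(r)=\frac\theta2\log r+\log\log r+O(1)$. Consequently,
\begin{equation}\label{e:int}
\int_{2\pi}^\infty r^{\theta-1}U^2\,r^{d-1}\,dr
\le C\int_{2\pi}^\infty\frac{dr}{r\log^2r}<\infty .
\end{equation}
Direct differentiation shows that $-\Delta U+QU=U$ almost everywhere,
where
\[
Q=\Phi'^2-\Phi''-2\Phi'\cot r-\frac{(d-1)(d-3)}{4r^2}
=\frac{q(r)}r+O\Bigl(\frac1{r\log r}\Bigr).
\]

The function $U$ is positive for $2\pi<r<3\pi$. Using a radial cutoff
in this annulus, we join it to the constant $1$. This gives a radial
function $u\in W^{2,\infty}_{\rm loc}(\R^d)$ that is positive for
$r\le5\pi/2$ and equals $U$ for $r\ge5\pi/2$. Put $V=1+\Delta u/u$ in
the first region and $V=Q$ in the second. Then $V$ is real and
bounded, and $-\Delta u+Vu=u$.

Let $V_2=q_2(r)/r$ for $r\ge1$, let $V_2=0$ for $r<1$, and let
$V_1=V-V_2$. Then $rV_1=q_1+o(1)$. All jumps of $q_2$ are downward, so
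$x\cdot\nabla V_2\le b+O(1/r)$ in the sense of distributions for
$r>1$. Thus \eqref{e:hyp} holds, and \eqref{e:int} gives the required
integrability of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $E>\Lambda(a,b)$, then $\theta<1$, and
Theorem~\ref{t:growth}(1) with $s=0$ shows that an $L^2$ solution of
$Hu=Eu$ vanishes in $\{r>R_0\}$ for every $R_0>0$. So $E$ is not an
eigenvalue.

If $0<E\le\Lambda(a,b)$, then $\theta\ge1$, and the solution from
Theorem~\ref{t:growth}(2) lies in $L^2(\R^d)$. So does
$\Delta u=(V-E)u$. Hence $u\in H^2(\R^d)$ is an eigenfunction.

The last assertion is the case $V_2=0$, $b=0$. Indeed,
$\Lambda(a,0)=4a^2/\pi^2$, and the example above has $V_2=0$ when
$b=0$.
\end{proof}

\begin{remark}
The assumption that $V$ is real cannot be dropped. For $\beta>1/2$,
the function $r^{-(d-1)/2-\beta}e^{i\sqrt E\,r}$ is square integrable
in $\{r>1\}$. It solves $-\Delta u+Vu=Eu$ there with
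$V=-2i\beta\sqrt E/r+O(r^{-2})$. Thus, for complex potentials with
$|V|\le(a+o(1))/r$, every $E\in(0,a^2)$ admits a nonzero solution that
is square integrable near infinity.
\end{remark}

\end{document}
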